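\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\LARGE\bf A Lefschetz theorem for totally geodesic\\[2mm]
hypersurfaces in hyperbolic manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
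\end{center}

\begin{abstract}
Let $M$ be a hyperbolic manifold of finite volume and dimension $n\geq 4$. We prove that, with finitely many exceptions, the fundamental group of an immersed totally geodesic hypersurface of finite volume normally generates a subgroup of $\pi_1(M)$ of finite index, bounded in terms of $M$. We also prove a connectedness theorem of Bertini type for finite covers. It implies that an arithmetic lattice with infinitely many congruence hypersurfaces is a congruence lattice, which is false for $n=3$. The proof combines the density of large hypersurfaces, which comes from Ratner theory, with strong approximation for spin groups.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Totally geodesic hypersurfaces}

Let $M=\Gamma\backslash\Hy^n$ be a hyperbolic manifold or orbifold of finite volume, $n\geq 3$. By a {\bf hypersurface} we always mean a connected immersed totally geodesic hypersurface $N\to M$ of finite volume. It corresponds to a $\Gamma$-orbit of hyperplanes in $\Hy^n$, and $\pi_1(N)$ is the stabilizer of one of them.

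Bader, Fisher, Miller and Stover \cite{BFMS} proved that $M$ is arithmetic if it has infinitely many hypersurfaces. In that case the hypersurfaces are often compared to the hyperplane sections of a projective variety. Bergeron \cite{Be} and Bergeron--Clozel \cite{BC} proved Lefschetz properties for congruence manifolds: a rational cohomology class of small degree is detected by its restrictions to the family of all Hecke translates of a hypersurface. Bergeron, Haglund and Wise \cite{BHW} proved that the homology of a hypersurface injects after passing to finite covers. These results concern (co)homology, and they use either infinitely many hypersurfaces or a cover of $M$.

\subsection{The Lefschetz problem for the fundamental group}

The classical Lefschetz theorem says that a single hyperplane section carries the fundamental group. This cannot hold literally here, since $\pi_1(N)$ always has infinite index in $\pi_1(M)$. However, $N$ is the normalization of its image, which has many self-crossings. For singular curves on surfaces, Nori \cite{No} proposed the following substitute. If a curve has positive self-intersection, do the fundamental groups of the normalizations of its components {\em normally} generate a subgroup of finite index? We study the hyperbolic counterpart of his question.

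\begin{problem}\label{problem}
Is the normal closure of $\pi_1(N)$ of finite index in $\pi_1(M)$ for all but finitely many hypersurfaces $N$?
\end{problem}

We do not know of a printed statement of Problem \ref{problem} in this form, nor of an earlier solution for any $M$ with infinitely many hypersurfaces. In higher rank the analogous assertion follows from the normal subgroup theorem of Margulis. A hyperbolic lattice has uncountably many infinite quotients, and the problem asks for one finite list of exceptions that is valid for all of them.

\subsection{Main results}

\begin{theorem}\label{main}
Let $M$ be a hyperbolic orbifold of finite volume and dimension $n\geq 4$. There is a constant $C$ such that, for all but finitely many hypersurfaces $N$, the normal closure of $\pi_1(N)$ has index at most $C$ in $\pi_1(M)$.
\end{theorem}

\noindent{\bf Proof:} See Subsection \ref{sec-normal}. \qed

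\medskip

In other words, outside a finite list, no hypersurface lifts to any connected regular cover of $M$ of degree greater than $C$, finite or infinite.

\begin{remark}
Exceptions do occur. An embedded two-sided non-separating hypersurface, such as those of Millson \cite{Mi}, defines a surjection $\pi_1(M)\to\Z$ which kills $\pi_1(N)$. Also, one cannot always take $C=1$ (Remark \ref{not-one}).
\end{remark}

Our other results concern arithmetic subgroups $\Gamma$ of the spin group of a quadratic form of signature $(n,1)$, as in Subsection \ref{sec-arith}. Denote by $\Gamma^c$ the smallest congruence subgroup containing $\Gamma$. The next theorem is an analogue of Bertini's irreducibility theorem.

\begin{theorem}\label{bertini}
Let $n\geq 4$. All but finitely many hypersurfaces of $\Gamma^c\backslash\Hy^n$ have exactly one hypersurface of $\Gamma\backslash\Hy^n$ above them.
\end{theorem}

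\noindent{\bf Proof:} See Theorem \ref{bertini2}. \qed

\begin{corollary}\label{congruence}
Let $n\geq 4$.
\begin{description}
\item[(i)] If $\Gamma$ is a congruence subgroup, then so is the normal closure of $\pi_1(N)$, for all but finitely many $N$.
\item[(ii)] If infinitely many hypersurfaces of $\Gamma\backslash\Hy^n$ are congruence, then $\Gamma$ is a congruence subgroup.
\end{description}
\end{corollary}

\noindent{\bf Proof:} See Subsection \ref{sec-cong}. \qed

\begin{remark}
Assertion (ii) is false for $n=3$ (Remark \ref{kubota}). We do not know whether Theorem \ref{main} holds for $n=3$.
\end{remark}

Here is the idea of the proof. Let $Q$ be the quotient of $\pi_1(M)$ by the normal closure of $\pi_1(N)$. Two lifts of $N$ to $\Hy^n$ have a relative position in $Q$. We show that, if the lifts cross and satisfy a fixed congruence, this position lies in a set whose size is independent of $N$. For this we join the two lifts by a chain of four pairs of hyperplanes, all of the same arithmetic type. On the other hand, when $N$ is large its lifts are almost dense, so any two lifts meeting a given ball are crossed by a third one. Hence large balls in a finite index subgroup of $Q$ have bounded size, and $Q$ is finite.

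Moving vectors by means of stabilizers of other vectors and strong approximation is a method of Kneser \cite{K1}, who used it in higher rank; see also \cite{ER}. In rank one, strong approximation is available only for crossing hyperplanes, and ergodic theory compensates for this restriction.

Section \ref{sec-prelim} contains the arithmetic preliminaries, and Section \ref{sec-erg} the density theorem. The chains are constructed in Section \ref{sec-pairs}. The main results are proved in Section \ref{sec-proof}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Arithmetic lattices and rational hyperplanes}\label{sec-arith}

Let $F$ be a totally real number field, $O$ its ring of integers and $\Af$ its ring of finite ad\`eles. The letter $p$ denotes a prime ideal of $O$, and $\sigma$ a real place. Let $V$ be an $F$-space of dimension $n+1\geq 5$ with a symmetric bilinear form which has signature $(n,1)$ at one place $\sigma_0$ and is positive definite at the others. The group $G=\Spin(V)$ acts on $\Hy^n$ through $\sigma_0$.

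An arithmetic subgroup $\Gamma\subset G(F)$ preserves an $O$-lattice $L\subset V$ with $\ip LL\subset O$. Let $K_p$ be the stabilizer of $L_p$ in $G(F_p)$, and put
\[
K=\prod_p K_p,\qquad \Gamma_0=G(F)\cap K .
\]
Then $\Gamma$ has finite index in $\Gamma_0$. A {\bf congruence subgroup} is the intersection of $G(F)$ with a compact open subgroup of $G(\Af)$.

A vector $v\in V$ with $\ip vv$ totally positive defines a {\bf rational hyperplane} $v^\perp\subset\Hy^n$, and by \cite{BH} a hypersurface. We write $\Gamma_v$ for the stabilizer of $v$. The hypersurface is {\bf congruence} if $\Gamma_v$ is a congruence subgroup of $\Spin(v^\perp)$. By the Borel density theorem, every hypersurface comes from a rational hyperplane. ``For almost all $v$'' means ``for all lines $Fv$ outside finitely many $\Gamma$-orbits''.

\begin{theorem}[{\cite[Theorem 1.1]{BFMS}, \cite[Corollary 5.12]{BBKS}}]\label{arithmeticity}
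If a hyperbolic $n$-orbifold of finite volume has infinitely many hypersurfaces, then its fundamental group is commensurable with the image of a group $\Gamma_0$ as above. \qed
\end{theorem}

\begin{definition}
Two vectors of $V$ {\bf cross} if they span a totally positive definite plane. Equivalently, their hyperplanes meet transversally in $\Hy^n$. A vector or a pair of vectors of $L_p$ is {\bf primitive} if it is linearly independent modulo $p$.
\end{definition}

Let $S$ be the set of primes of $O$ above a large finite set of rational primes. We assume that $S$ contains the ramified primes and the divisors of $6$, and that $L_p$ is unimodular for $p\notin S$. By the finiteness of the class group and the unit theorem, for $S$ large enough every rational hyperplane is defined by a {\bf normalized} vector. This means a vector $v\in L$ such that
\begin{itemize}
\item $v$ is primitive at each $p\notin S$;
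\item $v$ lies in a fixed compact subset of $V_p\setminus\{0\}$ for each $p\in S$;
\item the real conjugates of $\ip vv$ have uniformly bounded ratios.
\end{itemize}
These properties persist when $S$ is enlarged.

\subsection{Vectors over local fields}

\begin{lemma}\label{witt}
Let $p\notin S$. Two primitive vectors of $L_p$ with the same square are $K_p$-conjugate. Two primitive pairs with the same Gram matrix are $K_p$-conjugate, provided that this matrix is non-zero modulo $p$.
\end{lemma}

\noindent{\bf Proof:} They are conjugate under the orthogonal group of $L_p$, by Witt's theorem over local rings \cite[\S 4]{K2}. Elements of this group have unit spinor norms. The orthogonal complement of the vector or pair contains a unimodular lattice of rank $n-2\geq 2$, which represents all units. Composing with reflections in this lattice, we make both the determinant and the spinor norm trivial. \qed

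\begin{lemma}\label{local-solution}
Let $p\notin S$, let $P\subset L_p$ be a direct summand of rank two, $f:P\to O_p$ a linear form, and $q\in O_p$. Denote reduction modulo $p$ by a bar, and let $R$ be the radical of $\bar P$. Assume one of the following.
\begin{description}
\item[(a)] $\bar f|_R\neq 0$.
\item[(b)] $R=0$.
\item[(c)] $\dim R=1$, and $\bar f=\ip{c_0}{\cdot}$ for some $c_0\in\bar P$ with $\ip{c_0}{c_0}\neq\bar q$.
\end{description}
Then there is $c\in L_p$ with $\ip c\cdot|_P=f$, $\ip cc=q$ and $\bar c\notin\bar P$.
\end{lemma}

\noindent{\bf Proof:} The three equations have independent differentials at any $\bar c\notin\bar P$. By Hensel's lemma, it suffices to solve them modulo $p$.

In case (a), take $c_1\in\bar L_p$ representing $\bar f$, and $r\in R$ with $\bar f(r)\neq 0$. Some vector $c_1+\mu r$ has square $\bar q$. It is not in $\bar P$, as it is not orthogonal to $r$.

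In cases (b) and (c), $\bar f$ is represented by some $c_0\in\bar P$. The space $\bar P^\perp/R$ is non-degenerate, of dimension at least $3$ in case (b) and at least $2$ in case (c). So there is $z\in\bar P^\perp\setminus R$ of square $\bar q-\ip{c_0}{c_0}$. Take $c_0+z$. \qed

\medskip

At the primes in $S$ we use only the fact that submersions of $p$-adic manifolds are open.

\begin{lemma}\label{nearby}
Let $p$ be any prime, and $w$ a non-zero vector or a linearly independent pair in $V_p$. Then $w$ has a neighbourhood in which any two elements with the same Gram matrix are $K_p$-conjugate.
\end{lemma}

\noindent{\bf Proof:} The Gram map is a submersion at $w$, and the kernel of its differential is $\mathfrak{so}(V_p)\cdot w$. Take a small slice $\Sigma$ through $w$, transversal to this kernel, on which the Gram map is injective. The action map on $K_p\times\Sigma$ is a submersion at $(1,w)$. Hence $K_p\Sigma$ is a neighbourhood as required. \qed

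\subsection{Approximation}

Let $W\subset V$ be a non-degenerate subspace of dimension at least $3$ which is indefinite at $\sigma_0$. We use two classical facts.
\begin{itemize}
\item Strong approximation: $\Spin(W)(F)$ is dense in the group of ad\`elic points away from $\sigma_0$ \cite[Theorem 7.12]{PR}.
\item The spinor norms of elements of $\SO(W)(F)$ are the elements of $F^\times$ which are positive at all $\sigma\neq\sigma_0$ \cite[101:8]{OM}.
\end{itemize}

\begin{lemma}\label{one-class}
If two totally positive vectors of $V$, or two crossing pairs, are $K$-conjugate, then they are $\Gamma_0$-conjugate.
\end{lemma}

\noindent{\bf Proof:} Write $w'=kw$ with $k\in K$, and put $W=w^\perp$. This space is indefinite at $\sigma_0$, and $\dim W\geq n-1\geq 3$. Witt's theorem gives $g\in\SO(V)(F)$ with $gw=w'$. After correcting its spinor norm by $\SO(W)(F)$, we may take $g\in G(F)$. Then $g^{-1}k\in\Spin(W)(\Af)$, so $g^{-1}k=uk'$ with $u\in\Spin(W)(F)$ and $k'\in K$. The element $gu$ lies in $\Gamma_0$ and maps $w$ to $w'$. \qed

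\medskip

The next lemma is standard spinor genus theory; compare \cite{CX}. It allows us to avoid spinor exceptions when $n=4$.

\begin{lemma}\label{decomposition}
Let $W$ be as above, $B\subset W$ a totally positive plane, and $K'$ an open subgroup of $\Spin(W)(\Af)$. Every $g\in\SO(W)(\Af)$ can be written as $k\gamma u$, where $k$ is in the image of $K'$, $\gamma\in\SO(W)(F)$ and $u\in\SO(B)(\Af)$.
\end{lemma}

\noindent{\bf Proof:} The field $E=F(\sqrt{-\det B})$ is totally imaginary. The group $\SO(B)$ consists of the elements $e/\bar e$, and the spinor norm of $e/\bar e$ is $N_{E/F}(e)$.

Represent the spinor norm of $g$ by a finite id\`ele $\theta$. Complete it by $1$ at the places $\sigma\neq\sigma_0$, and by $\pm1$ at $\sigma_0$, so that the quadratic character of $E/F$ is trivial on the result. By class field theory, $\theta=aN_{E/F}(e)$ for a finite id\`ele $e$ of $E$ and some $a\in F^\times$ positive at all $\sigma\neq\sigma_0$.

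Take $u=e/\bar e$, and $\gamma_1\in\SO(W)(F)$ of spinor norm $a$. Then $gu^{-1}\gamma_1^{-1}$ lifts to $\Spin(W)(\Af)=K'\cdot\Spin(W)(F)$. \qed

\begin{corollary}\label{quadric}
Let $\Pi\subset V$ be a totally positive plane, $w\in\Pi$ and $q\in F$. Suppose that $q-\ip ww$ is negative at $\sigma_0$ and positive at the other real places. Let
\[
Z=\{z\in w+\Pi^\perp\ :\ \ip zz=q\}.
\]
Then $Z(F)$ is dense in $Z(\Af)$.
\end{corollary}

\noindent{\bf Proof:} Let $w+\hat z\in Z(\Af)$ and $W=\Pi^\perp$. By the Hasse--Minkowski theorem there is $z_0\in W$ of square $q-\ip ww$. By Witt's theorem, $\hat z=gz_0$ with $g\in\SO(W)(\Af)$. The complement of $z_0$ in $W$ is totally positive, of dimension $n-2\geq 2$. Choosing $B$ inside it, we get $\hat z=k\gamma z_0$ with $k$ arbitrarily close to $1$. \qed

\medskip

Finally, we need a crude sieve.

\begin{lemma}\label{sieve}
Let $\Lambda$ be an $O$-lattice of rank one or two, with a Euclidean norm on $\Lambda\otimes_\Z\R$. Assume that $\Lambda$ has a $\Z$-basis of vectors of length at most $C$. Let $T$ be a finite set of primes not dividing $6$. For each $p\in T$, fix at most three affine hyperplanes in the $O/p$-space $\Lambda/p\Lambda$. Then every ball of radius $C'\cdot 32^{|T|}$ contains a point of $\Lambda$ avoiding all these hyperplanes. Here $C'$ depends only on $C$ and $F$.
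\end{lemma}

\noindent{\bf Proof:} Identify $\Lambda$ with $\Z^m$ using the basis. A coset of a subgroup of index $j$ has $r^m/j+O_m(r^{m-1})$ points in any cube of side $r\geq 1$, as one sees from a triangular basis of the subgroup. The admissible points have density at least $4^{-|T|}$. By inclusion--exclusion, the cube contains at least $4^{-|T|}r^m-O_m(8^{|T|}r^{m-1})$ of them. \qed

\begin{remark}\label{few-primes}
If the primes of $T$ divide a non-zero element of $O$ of norm $X^{O(1)}$, then $|T|=O(\log X/\log\log X)$. The radius above is then $X^{o(1)}$.
\end{remark}

\section{Ergodic theory and density of hypersurfaces}\label{sec-erg}

We use the following known consequence of Ratner theory. It underlies the work of Amerik and Verbitsky on the cone conjecture, and is proved in \cite[Section 4]{AV} for $F=\Q$. See \cite[Section 3]{BFMS} for arbitrary lattices.

\begin{theorem}\label{density}
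Let $\Delta$ be a lattice in $\SO^+(n,1)$, $n\geq 3$. Let $H_i$ be pairwise $\Delta$-inequivalent hyperplanes whose stabilizers have finite covolume. Then every non-empty open set of hyperplanes contains a $\Delta$-translate of $H_i$, for all large $i$.
\end{theorem}

\noindent{\bf Proof:} We recall the argument. Each $H_i$ gives a closed orbit of $\SO^+(n-1,1)$ in $\Delta\backslash\SO^+(n,1)$, with an invariant probability measure $\mu_i$. No hypersurface is contained in a cusp, so all these orbits meet one compact set. By \cite[Theorem 6.1]{DM}, every limit of the $\mu_i$ is a probability measure.

By \cite[Theorem 1.1]{MS}, such a limit is homogeneous, and its support contains small translates of almost all orbits of the subsequence. The subgroup $\SO^+(n-1,1)$ is maximal among proper connected subgroups and has finite index in its normalizer. Since the orbits are distinct, the limit is the Haar measure. \qed

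\begin{corollary}\label{third}
Let $\Delta$ and $H_i$ be as above, and let $\mathcal E$ be a finite set of isometries of $\Hy^n$. For all large $i$ there is $H\in\Delta H_i$ such that, for each $g\in\mathcal E$, some hyperplane of $\Delta H_i$ meets both $H$ and $gH$ transversally.
\end{corollary}

\noindent{\bf Proof:} Fix a hyperplane $H^*$. For each $g\in\mathcal E$, choose a hyperplane $H_g^*$, different from $H^*$ and $gH^*$, through a point of each of them. Transversal intersection is an open condition. Approximate $H^*$ and the $H^*_g$ using Theorem \ref{density}. \qed

\section{Pairs of crossing hyperplanes}\label{sec-pairs}

In this section, $\Gamma$ is a normal subgroup of $\Gamma_0$ of index $d$. It need not be a congruence subgroup. We fix a sequence of normalized vectors $v_i$ spanning pairwise $\Gamma_0$-inequivalent lines. Our aim is the following theorem.

\begin{theorem}\label{chain}
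After passing to a subsequence, there are vectors $a_i\in\Gamma v_i$ and a congruence subgroup $\Gamma_1\subset\Gamma_0$, independent of $i$, with the following property. Let $\tau_i$ be the $\Gamma_0$-orbit of the pair $(a_i,v_i)$. If $x,y\in\Gamma_1v_i$ cross, then there are $c,z,c'\in V$ such that
\[
(c,x),\quad (c,z),\quad (c',z),\quad (c',y)\ \in\ \tau_i .
\]
\end{theorem}

We usually drop the index $i$. Put $q=\ip vv$ and $X=N_{F/\Q}(q)^{1/[F:\Q]}$. The vectors of $L$ with a given non-zero square form finitely many $\Gamma_0$-orbits \cite{BH}. Therefore $X\to\infty$, and $\sigma(q)\asymp X$ for every $\sigma$.

\subsection{A reference pair}

We first construct the pair $(a,v)$. The condition $a\in\Gamma v$ is not a congruence condition. We achieve it by using the $d$-th power of a hyperbolic translation.

\begin{lemma}\label{translation}
There are a plane $\Pi_0\subset V$ of signature $(1,1)$ at $\sigma_0$ and an element $h_0\in\Gamma_0\cap\Spin(\Pi_0)$ with the following property. For $h=h_0^d$, the number $\lambda=1-\frac12\operatorname{tr}(h|_{\Pi_0})$ satisfies $\sigma_0(\lambda)<0$ and $\sigma(\lambda)>1$ for all $\sigma\neq\sigma_0$.
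\end{lemma}

\noindent{\bf Proof:} Let $U\subset V$ have signature $(2,1)$ at $\sigma_0$. Take a torsion-free congruence subgroup of $\Gamma_0\cap\Spin(U)$. If $F=\Q$, let $h_0$ be any hyperbolic element of it.

If $F\neq\Q$, then $U$ is anisotropic, and all non-trivial elements of this subgroup are hyperbolic. The subgroup is dense in $\prod_{\sigma\neq\sigma_0}\Spin(3)$ by strong approximation. Choose $h_0$ so that $h_0^d$ rotates by an obtuse angle at each $\sigma\neq\sigma_0$.

In both cases take $\Pi_0=(h_0-1)U$. \qed

\medskip

Let $e_1,e_2$ be an orthogonal basis of $\Pi_0$, with squares $\epsilon_1,\epsilon_2$ and $\sigma_0(\epsilon_1)<0$. Then $\lambda\epsilon_1$ is totally positive. Enlarge $S$ so that, for $p\notin S$, we have $e_1,e_2\in L_p$ and $\epsilon_1,\epsilon_2,\lambda\in O_p^\times$. From now on $S$ is fixed. Note that $\det\bigl((h-1)|_{\Pi_0}\bigr)=2\lambda$. If a vector $x$ has orthogonal projection $u$ to $\Pi_0$, then
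\begin{equation}\label{eq-h}
\ip{hx}{x}=\ip xx-\lambda\ip uu .
\end{equation}

\begin{proposition}\label{reference}
After passing to a subsequence, there are vectors $a\in\Gamma v$ such that, with $t=\ip av$, the following holds.
\begin{description}
\item[(i)] For $p\in S$, the pairs $(a,v)$ converge to a linearly independent pair $(a_p,b_p)$ in $V_p$.
\item[(ii)] For $p\notin S$, the pair $(a,v)$ is primitive, and $p$ does not divide both $q$ and $t$.
\item[(iii)] $\sigma_0(t/q)\to 99/100$, and $\sigma(t/q)\to 0$ for $\sigma\neq\sigma_0$.
\end{description}
\end{proposition}

\noindent{\bf Proof. Step 1: the primes in $S$.} We may assume that $v$ converges in $V_p\setminus\{0\}$ for each $p\in S$. Near the limit, the quadric through it is a manifold of dimension $n$. So this quadric contains a point outside $\Pi_{0,p}\cup\Pi_{0,p}^\perp$ in the neighbourhood given by Lemma \ref{nearby}. At that point, the map sending a vector to its square and its projection to $\Pi_{0,p}$ is a submersion.

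We obtain a compact set $C_p\subset V_p\setminus(\Pi_{0,p}\cup\Pi_{0,p}^\perp)$ and a non-empty open set $U_p\subset\Pi_{0,p}$ such that, for large $i$, every $u\in U_p$ is the projection of a vector of $C_p\cap K_pv$.

\medskip
\noindent{\bf Step 2: choosing the projection.} Fix $\alpha_0\in F$ and $\beta\in F^\times$, integral outside $S$, and an ideal $\mathfrak n$ supported on $S$, such that
\[
u=\alpha e_1+\beta e_2\in U_p\qquad\text{for all }\alpha\in\alpha_0+\mathfrak n\text{ and }p\in S .
\]
For each $p\notin S$ dividing $q\beta$, we require $\ip uu=\alpha^2\epsilon_1+\beta^2\epsilon_2$ to be a unit. This excludes at most two residues of $\alpha$. By Lemma \ref{sieve} and Remark \ref{few-primes}, there is such an $\alpha$ within distance $X^{o(1)}$ of any point of $F\otimes_\Q\R$. We choose it so that $\lambda\ip uu/q$ tends to $1/100$ at $\sigma_0$, and to $1$ at the other real places.

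Then $u$ is primitive outside $S$. The number $t=q-\lambda\ip uu$ satisfies (iii), and is coprime to $q$ outside $S$. By Lemma \ref{translation}, the number $\rho=q-\ip uu$ is totally positive for large $i$.

\medskip
\noindent{\bf Step 3: an ad\`elic pair.} For $p\in S$, choose $\hat x_p\in C_p\cap K_pv$ with projection $u$. For $p\notin S$, the lattice $L_p\cap\Pi_{0,p}^\perp$ is unimodular of rank at least $3$, so it has a primitive vector $\hat w_p$ of square $\rho$. Put $\hat x_p=u+\hat w_p$. By Lemma \ref{witt}, $\hat x\in Kv$.

We have $h\hat x-\hat x=(h-1)u$. Hence the pair $(h\hat x,\hat x)$ is primitive outside $S$. At $p\in S$ it lies in a fixed compact set of linearly independent pairs. By \eqref{eq-h}, $\ip{h\hat x}{\hat x}=t$.

\medskip
\noindent{\bf Step 4: a rational pair.} By the Hasse--Minkowski theorem there is $w\in\Pi_0^\perp$ of square $\rho$. Put $x=u+w$. Then $\hat x=gx$ for some $g\in\SO(\Pi_0^\perp)(\Af)$.

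Apply Lemma \ref{decomposition} to $W=V$ and a plane $B\subset(\Pi_0+Fw)^\perp$. After changing $g$ by an element of $\SO(B)(\Af)$, we have $g=k\gamma$ with $k\in K$ and $\gamma\in\SO(V)(F)$. The group $\SO(V)$ acts on $G$ by conjugation. Since $g$ fixes $\Pi_0$ pointwise, it centralizes $h_0$. Therefore
\[
h_1:=\gamma h_0\gamma^{-1}=k^{-1}h_0k\ \in\ G(F)\cap K=\Gamma_0,
\]
and so $h_1^d\in\Gamma$. The vector $x_1=\gamma x=k^{-1}\hat x$ lies in $\Gamma_0v$ by Lemma \ref{one-class}, and
\[
(h_1^dx_1,\,x_1)=k^{-1}(h\hat x,\,\hat x).
\]
Move this pair by an element of $\Gamma_0$ to a pair $(a,v)$. As $\Gamma$ is normal, $a\in\Gamma v$. Properties (ii) and (iii) hold, and (i) holds along a subsequence. \qed

\subsection{Good pairs}

Let $\tau=\Gamma_0\cdot(a,v)$. We now describe pairs $(x,y)$ which are the base of an isosceles triangle with both legs in $\tau$.

Fix $p\in S$. Let $A_p\times B_p^0$ be an open neighbourhood of $(a_p,b_p)$ as in Lemma \ref{nearby}. The vectors $b$ near $b_p$ for which $(a_p,b)$ has the same Gram matrix as $(a_p,b_p)$ form a manifold of dimension $n-1\geq 3$. Choose such a vector $b_p'\in B_p^0$ outside the span of $a_p$ and $b_p$. The map
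\[
(c,x,y)\longmapsto\bigl(x,\ y,\ \ip cx,\ \ip cy,\ \ip cc\bigr)
\]
is a submersion at $(a_p,b_p,b'_p)$. So there are compact open neighbourhoods $B_p\ni b_p$ and $B_p'\ni b_p'$ inside $B_p^0$ with the following property. For large $i$ and all $(x,y)\in B_p\times B_p'$, the equations
\begin{equation}\label{eq-c}
\ip cx=\ip cy=t,\qquad \ip cc=q
\end{equation}
have a solution $c\in A_p$.

\begin{definition}\label{good}
A pair $(x,y)$ of vectors of $V$ of square $q$, with $s=\ip xy$, is {\bf good} if
\begin{description}
\item[(i)] $(x,y)\in B_p\times B'_p$ for $p\in S$;
\item[(ii)] for $p\notin S$, the pair is primitive in $L_p$, and $p\nmid q-s$ whenever $p\mid q(q^2-t^2)$;
\item[(iii)] $|\sigma(s)|\leq\frac45\sigma(q)$ for all $\sigma$.
\end{description}
\end{definition}

\begin{proposition}\label{triangle}
For large $i$ and every good pair $(x,y)$, there is $c\in V$ with $(c,x)\in\tau$ and $(c,y)\in\tau$.
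\end{proposition}

\noindent{\bf Proof:} By (iii), the plane $\Pi$ spanned by $x$ and $y$ is totally positive. The equations \eqref{eq-c} define the quadric $Z$ of Corollary \ref{quadric}, with
\[
w=\frac{t}{q+s}(x+y),\qquad \ip ww=\frac{2t^2}{q+s}.
\]
Note that $2\cdot(0.99)^2>1+\frac45$. Hence, for large $i$, the number $q-\ip ww$ is negative at $\sigma_0$ and positive at the other real places.

Let $Z_p$ be the set of $c\in Z(F_p)$ such that both $(c,x)$ and $(c,y)$ are $K_p$-conjugate to $(a,v)$. It is open by Lemma \ref{nearby}. For $p\in S$ it is non-empty, by the choice of $B_p$ and $B_p'$.

Let $p\notin S$. By Lemma \ref{witt} and Proposition \ref{reference}(ii), $Z_p$ contains every integral solution of \eqref{eq-c} for which $(c,x)$ and $(c,y)$ are primitive. In particular, it contains all integral solutions if $p\nmid q^2-t^2$. To see that it is non-empty, apply Lemma \ref{local-solution} with $P=O_px+O_py$ and $f(x)=f(y)=t$.

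If $p\nmid q^2-s^2$, we are in case (b). Otherwise $s\equiv\pm q$, and $p\nmid q$ by Definition \ref{good}(ii). So $\dim R=1$, and there are two possibilities.
\begin{itemize}
\item If $s\equiv-q$, then $R$ is spanned by $\bar x+\bar y$. We are in case (a) if $t\not\equiv0$, and in case (c) with $c_0=0$ if $t\equiv 0$.
\item If $s\equiv q$, then $p\nmid q^2-t^2$ by Definition \ref{good}(ii). We are in case (c) with $c_0=(\bar t/\bar q)\bar x$.
\end{itemize}

By Corollary \ref{quadric}, some $c\in Z(F)$ lies in all the sets $Z_p$. The vectors $a$ and $v$ cross by Proposition \ref{reference}(iii), so Lemma \ref{one-class} finishes the proof. \qed

\subsection{From crossing pairs to good pairs}

Let $\Gamma_1$ be the group of elements of $\Gamma_0$ which preserve $B_p$ for all $p\in S$. It is a congruence subgroup independent of $i$. For large $i$, we have $\Gamma_1v\subset B_p$.

\begin{proposition}\label{subdivide}
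For large $i$ and all crossing vectors $x,y\in\Gamma_1v$, there is $z\in V$ such that $(x,z)$ and $(y,z)$ are good.
\end{proposition}

\noindent{\bf Proof:} Let $\Pi$ be the span of $x$ and $y$, and $s=\ip xy$. Put $P=\Pi\cap L$, and let $P^\#\subset\Pi$ be its $O$-dual. We first choose the projection $w$ of $z$ to $\Pi$. All constants below are independent of $i$, $x$ and $y$.

\medskip
\noindent{\bf Step 1: the primes in $S$.} Let $p\in S$. The bases $(u_1,u_2)$ of direct summands of $L_p$ of rank two form a compact set. For each such basis, choose $z_0\in B_p'$ outside its span, with the same square as $b_p'$. The map
\[
(u_1,u_2,z)\longmapsto\bigl(u_1,\ u_2,\ \ip z{u_1},\ \ip z{u_2},\ \ip zz\bigr)
\]
is a submersion at $(u_1,u_2,z_0)$, and $q$ converges to the square of $b'_p$.

By compactness there is a constant $e$ such that, for large $i$, the following holds for some $w_p\in\Pi_p$. Every element of $w_p+p^eP_p^\#$ is the projection of a vector of $B_p'$ of square $q$.

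\medskip
\noindent{\bf Step 2: a lattice with a short basis.} Give $\Pi\otimes_\Q\R$ the Euclidean structure $\Tr_{F/\Q}\ip\cdot\cdot$. It is integral on $P$, so non-zero vectors of $P$ have length at least $1$. By Mahler's transference theorem \cite[Chapter VIII]{Ca}, the $\Z$-dual lattice $P^\vee$ has a basis of bounded length.

The lattices $P^\vee$ and $P^\#$ differ by the different of $F$, which is supported on $S$. So, for a suitable fixed integer $m$, the lattice $\Lambda=mP^\vee$ satisfies
\[
\Lambda_p\subset p^eP_p^\#\quad(p\in S),\qquad \Lambda_p=P^\#_p\quad(p\notin S).
\]
Choose $w_1\in\Pi$ which lies in $w_p+p^eP_p^\#$ for $p\in S$, and in $P_p^\#$ for $p\notin S$. We shall take $w\in w_1+\Lambda$.

\medskip
\noindent{\bf Step 3: the sieve.} Let $T$ be the set of primes outside $S$ dividing $q(q^2-s^2)(q^2-t^2)$. This is a non-zero element of $O$, of norm $X^{O(1)}$. For $p\in T$ we require
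\[
\ip wx\not\equiv q,\qquad \ip wy\not\equiv q\pmod p .
\]
If $P/pP$ has a non-zero radical, we also require $\ip wr\not\equiv0$ for one chosen non-zero vector $r$ of this radical. These conditions exclude at most three affine lines modulo $p$.

Choose a sign $\varepsilon$ with $\varepsilon\sigma_0(s)\leq 0$. Let $w^*\in\Pi\otimes_\Q\R$ vanish at all $\sigma\neq\sigma_0$, and satisfy
\[
\ip{w^*}x=\tfrac34q,\qquad\ip{w^*}y=\tfrac34\varepsilon q\qquad\text{at }\sigma_0 .
\]
At $\sigma_0$ its square is $\frac98q^2/(q-|s|)\geq\frac98q$. By Lemma \ref{sieve} and Remark \ref{few-primes}, there is an admissible $w\in w_1+\Lambda$ within distance $X^{o(1)}$ of $w^*$.

For large $i$, the numbers $\ip wx$ and $\ip wy$ then satisfy the bound in Definition \ref{good}(iii). Moreover, $q-\ip ww$ is negative at $\sigma_0$ and positive at the other real places.

\medskip
\noindent{\bf Step 4: the vector $z$.} Consider the quadric $Z$ of Corollary \ref{quadric}. For $p\in S$ it has a point in $B_p'$, by Step 1.

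For $p\notin S$, apply Lemma \ref{local-solution} to $P_p$ and $f=\ip w\cdot$. If the radical is non-zero, then $p\mid q^2-s^2$, and we are in case (a) by Step 3. Otherwise we are in case (b). Thus $Z$ has an integral point $z_p$ such that $(x,z_p)$ and $(y,z_p)$ are primitive. This condition is open. For almost all $p$ it holds at every integral point, because the Gram matrices of the two pairs are then unimodular.

Corollary \ref{quadric} gives $z\in Z(F)$ satisfying all these local conditions. The pairs $(x,z)$ and $(y,z)$ are good. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{chain}:} Take $z$ from Proposition \ref{subdivide}, and apply Proposition \ref{triangle} to $(x,z)$ and to $(y,z)$. \qed

\section{The proof of the Lefschetz theorem}\label{sec-proof}

\subsection{Normal closures}\label{sec-normal}

\begin{theorem}\label{main2}
Let $\Gamma$ be a normal subgroup of finite index in $\Gamma_0$, and let $Q_v$ be its quotient by the normal closure of $\Gamma_v$. There is a constant $C$ such that $|Q_v|\leq C$ for almost all $v$.
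\end{theorem}

\noindent{\bf Proof:} Otherwise there is a sequence $v_i$ as in Section \ref{sec-pairs} with $|Q_{v_i}|\to\infty$, where infinite values are allowed. Apply Theorem \ref{chain}, and drop the index $i$.

The formula $\phi(\gamma v)=[\gamma]$ defines a $\Gamma$-equivariant map $\phi:\Gamma v\to Q_v$. For $x,y\in\Gamma v$ put
\[
D(x,y)=\phi(x)^{-1}\phi(y).
\]
This function is $\Gamma$-invariant, and $D(x,y)D(y,z)=D(x,z)$. The set $\tau$ consists of at most $d=[\Gamma_0:\Gamma]$ orbits of $\Gamma$. Hence the set $\Sigma$ of values of $D$ on $\tau\cap(\Gamma v)^2$ has at most $d$ elements.

Since $a\in\Gamma v$ and $\Gamma$ is normal, the two members of any pair in $\tau$ lie in the same $\Gamma$-orbit. Put $\Delta=\Gamma\cap\Gamma_1$, and let $x,y\in\Delta v$ cross. The vectors $c,z,c'$ of Theorem \ref{chain} then lie in $\Gamma v$, and
\[
D(x,y)=D(c,x)^{-1}D(c,z)\,D(c',z)^{-1}D(c',y)\ \in\ (\Sigma^{-1}\Sigma)^2 .
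\]

The lattice $\Delta$ is finitely generated. Let $\mathcal E$ be the ball of radius $d^8$ in a word metric on $\Delta$. By Corollary \ref{third}, for large $i$ there is $x\in\Delta v$ such that, for each $g\in\mathcal E$, some $y\in\Delta v$ crosses both $x$ and $gx$. Therefore
\[
\phi(x)^{-1}\,[g]\,\phi(x)=D(x,y)D(y,gx)\ \in\ (\Sigma^{-1}\Sigma)^4 .
\]
So the image of $\mathcal E$ in $Q_v$ has at most $d^8$ elements.

In a group with more than $r$ elements, the ball of radius $r$ has more than $r$ elements. Thus the whole image of $\Delta$ has order at most $d^8$. This gives $|Q_v|\leq d^8[\Gamma:\Delta]$ for large $i$, a contradiction. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{main}:} We may assume that $M$ has infinitely many hypersurfaces. By Theorem \ref{arithmeticity}, some normal subgroup $\Gamma$ of finite index in a group $\Gamma_0$ maps onto a subgroup of finite index in $\pi_1(M)$. If $N$ is defined by $v$, then the normal closure of $\pi_1(N)$ contains the image of the normal closure of $\Gamma_v$ in $\Gamma$. Now apply Theorem \ref{main2}. \qed

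\begin{remark}\label{not-one}
Let $\Gamma\subset\Gamma_0$ be the principal congruence subgroup of level $p\notin S$. It maps onto the abelian group $\mathfrak{so}(L/pL)$. For normalized $v$, the image of $\Gamma_v$ annihilates $\bar v$. So in this case $Q_v$ is never trivial.
\end{remark}

\subsection{Finite covers and congruence subgroups}\label{sec-cong}

The following statement implies Theorem \ref{bertini}.

\begin{theorem}\label{bertini2}
Let $\Gamma\subset G(F)$ be an arithmetic subgroup. Then $\Gamma^cv=\Gamma v$ for almost all $v$. Equivalently, $\Gamma^c=\Gamma\cdot(\Gamma^c)_v$.
\end{theorem}

\noindent{\bf Proof:} If $\Gamma'$ is the normal core of $\Gamma$ in $\Gamma_0$, then $\Gamma^c=\Gamma\cdot(\Gamma')^c$. So we may assume that $\Gamma$ is normal in $\Gamma_0$. Suppose that the assertion fails along a sequence $v_i$ as in Section \ref{sec-pairs}, and apply Theorem \ref{chain}. As in the previous proof, crossing vectors of $\Gamma_1v$ lie in the same $\Gamma$-orbit.

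Apply Corollary \ref{third} to $\Delta=\Gamma\cap\Gamma_1$ and a finite generating set $\mathcal E$ of $\Gamma_1$. For large $i$ we obtain $x\in\Gamma v$ with $gx\in\Gamma x$ for all $g\in\mathcal E$. The group $\Gamma_0$ permutes the $\Gamma$-orbits, and the stabilizer of $\Gamma v$ contains both $\Gamma$ and $\Gamma_1$. It is therefore a congruence subgroup, and contains $\Gamma^c$. This is a contradiction. \qed

\medskip

\noindent{\bf Proof of Corollary \ref{congruence}(i):} By Theorem \ref{main2}, applied to the normal core of $\Gamma$, the normal closure of $\Gamma_v$ has index at most some $C$ for almost all $v$. Let $\Gamma_*$ be the intersection of the finitely many subgroups of $\Gamma$ of index at most $C$. Since $\Gamma$ is congruence, $\Gamma_*^c\subset\Gamma$. By Theorem \ref{bertini2}, $\Gamma_*^c\subset\Gamma_*\Gamma_v$ for almost all $v$. So the normal closure of $\Gamma_v$ contains the congruence subgroup $\Gamma_*^c$. \qed

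\medskip

\noindent{\bf Proof of Corollary \ref{congruence}(ii):} Put $d=[\Gamma_0:\Gamma]$ and $m=d!$. Let $v$ be a normalized vector with $\Gamma_v$ congruence, and let $K_{p,v}$ be its stabilizer in $K_p$. By strong approximation, $\Gamma_v=G(F)\cap J$ for an open subgroup $J$ of index at most $d$ in $\prod_pK_{p,v}$. This subgroup contains all $m$-th powers.

Let $p\notin S$ be prime to $m$, of residue characteristic $\ell$. The stabilizer of the primitive vector $v$ in $\Spin(L_p)$ is a smooth group scheme. Its special fibre is $\Spin_n$ or $\Spin_{n-1}\ltimes\mathbb G_a^{n-1}$. As $n-1\geq3$, the rational points of this fibre are generated by unipotent elements. Hence $K_{p,v}$ is generated by pro-$\ell$ subgroups, and lies in $J$.

For each of the finitely many remaining primes, choose an open subgroup $K_p'\subset K_p$ on which $k\mapsto\exp(\frac1m\log k)$ is defined and takes values in $K_p$. If $k$ fixes $v$, so does this $m$-th root. Thus $K_p'\cap K_{p,v}\subset J$.

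We have found a congruence subgroup $\Delta$, independent of $v$, with $\Delta_v\subset\Gamma$. Put $\Gamma'=\Gamma\cap\Delta$. Then $(\Gamma')^c\subset\Delta$, so the stabilizer of $v$ in $(\Gamma')^c$ lies in $\Gamma'$. There are infinitely many classes of such $v$, so Theorem \ref{bertini2} applies to one of them. It gives $(\Gamma')^c=\Gamma'$. Hence $\Gamma$ is a congruence subgroup. \qed

\begin{remark}\label{kubota}
For $n=3$, let $E=\Q(\sqrt{-3})$, and let $\chi$ be Kubota's cubic character on the subgroup of level $3$ in $\SL_2(O_E)$; see \cite{Ku}, \cite{BMS}. Its kernel $\Gamma$ is not a congruence subgroup. The character $\chi$ is trivial on matrices with rational entries. Since it comes from the metaplectic cover, it agrees on a congruence subgroup with its conjugate by any $g\in\SL_2(E)$. So $\Gamma$ meets every group $g\SL_2(\Q)g^{-1}$ in a congruence subgroup. This gives infinitely many congruence surfaces in $\Gamma\backslash\Hy^3$, and shows that the bound $n\geq4$ in Corollary \ref{congruence}(ii) is sharp.
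\end{remark}

\end{document}
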